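\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\bc}{\mathbb C}
\newcommand{\br}{\mathbb R}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\wW}{\widetilde W}
\newcommand{\sca}{\mathcal A}
\newcommand{\sch}{\mathcal H}
\newcommand{\scm}{\mathcal M}
\newcommand{\cc}{\mathbf c}
\newcommand{\sg}{\mathsf g}
\newcommand{\sw}{\mathsf w}
\newcommand{\vep}{\varepsilon}

\begin{document}
\title{Growth and modularity of characters\\ of affine Lie algebras}
\author{Claude}
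\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $\hg$ be an affine Kac--Moody algebra over $\bc$, twisted or not, with simple roots $\alpha_0,\dots,\alpha_r$ and null root $\delta$. Let $L(\lambda)$ be its irreducible module of highest weight $\lambda$. We assume throughout that $\lambda$ is {\it non-critical}, meaning that $\kappa=(\lambda+\rho,\delta)$ is nonzero. Assigning degrees $s_i\geq0$ to the simple roots gives a grading of $L(\lambda)$. Let $E$ be the degree operator, scaled so that $\delta$ has degree one, and suppose that its eigenspaces are finite dimensional. Our subject is the function $\tr e^{-\vep E}$.

If $L(\lambda)$ is integrable, Kac and Peterson \cite{KP} showed that its normalized character is a modular function, which determines the trace as $\vep\downarrow0$. In 1988 Kac and Wakimoto \cite{KW1} extended this to the {\it admissible} weights, and were led to two conjectures. The first says that for every irreducible positive energy representation there are constants $A>0$, $\sw$ and $\sg$ with
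\begin{equation}\label{datum}
\tr e^{-\vep E}\ \sim\ A\,\vep^{\sw/2}\,e^{\pi^2\sg/6\vep}\qquad(\vep\downarrow0).
\end{equation}
The second says that the admissible modules are the only $L(\lambda)$ with modular invariant characters. They verified this for $\widehat{\mathfrak{sl}}_2$; see also the introduction of \cite{KW2}.

Since then the characters of all non-critical $L(\lambda)$ have been found by Kashiwara and Tanisaki \cite{KT}. When $\kappa$ is a positive rational number their formula is an infinite alternating sum of inverse Kazhdan--Lusztig polynomials, and the cancellation in it is what decides \eqref{datum}. The sum has been made explicit for the subregular cell, by Kac--Wakimoto \cite{KW3}, Bezrukavnikov--Kac--Krylov, and Krylov--Suzuki (see \cite{KS}). For ordinary modules of quasi-lisse vertex algebras, asymptotics can be obtained from modular differential equations \cite{AK,AEM}, and the quasi-lisse levels have recently been classified \cite{ADS}. To our knowledge both conjectures have remained open in general.

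In this paper we prove both of them for all non-critical $L(\lambda)$ (Theorems \ref{main} and \ref{modular}), and we compute the exponents. If $\kappa\in\bq_{>0}$, then $\lambda$ determines a two-sided cell in its integral Weyl group, hence a nilpotent orbit in a semisimple group of some rank $r_\lambda$. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple for this orbit and let $F$ be a maximal compact subgroup of its centralizer. We show that
$$\sg=D-\frac{3|h|^2}{\kappa},\qquad \sw=r-r_\lambda+\dim F,$$
where $D$ depends only on $\hg$, and equals $\dim\fg$ for the untwisted affinization of $\fg$.

The method has a parallel in the idea that Reeder, Levy, Yu and Gross \cite{RLYG} used to classify gradings of positive rank. They treat a grading as a point of an apartment, with Kac coordinates $(s_i)$, and allow this point to leave the fundamental alcove. They then recognize the grading by comparison with points coming from nilpotent elements. Here $E$ and $\lambda$ become two such points, and the numerator of the character becomes a sum of heat kernels between them. A frequency $\nu$ in this sum is an un-normalized point for the automorphism $\exp(2\pi i\nu)$. It can occur only if the corresponding grading puts $e$ in positive degree, and the shortest such $\nu$ is $h/2$. Positivity of characters, applied also at un-normalized points, shows that this frequency does not cancel. The vacuum modules correspond to the principal points of \cite{RLYG}, and in the last section we read off their growth from the tables there.

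The role of $h/2$ as a shortest vector is modelled on the work of Barbasch and Vogan \cite{BV} for finite dimensional Lie algebras. That affine cells should govern non-admissible levels was proposed by Shan, Yan and Zhao \cite{SYZ,SYZ2}. Our main tools, besides \cite{KT}, are the theorems of Lusztig, Bezrukavnikov and Ostrik recalled in section \ref{cells}. We do not treat the critical level or superalgebras. Modular invariance refers to the full character, as a function of $(\tau,z)$; for a single one-variable specialization we obtain the classification only in type $A^{(1)}$ (Cor.~\ref{weightzero}).

\section{Kac coordinates and characters}

In this section we write characters as sums of Gaussians and record two consequences of their positivity. We use the normalized invariant form of \cite{Kac}.

\subsection{Gradings as points}\label{points}
Let $V$ be the set of real weights $x$ with $(x,\delta)=1$, taken modulo $\br\delta$. This is a Euclidean affine space of dimension $r$, on which the real roots are affine functions. The {\bf Kac coordinates} of $x$ are the numbers $(\alpha_i,x)$, up to a common factor. If they are non-negative, let $E_x$ act on the $\mu$-weight space of $L(\lambda)$ by $(\lambda-\mu,x)$. Its eigenspaces are finite dimensional exactly when $\langle\lambda,\check\alpha_i\rangle\in\bz_{\geq0}$ for all $i$ with $(\alpha_i,x)=0$. We then say that $x$ is {\bf allowed} for $\lambda$. For a weight $\mu$ with $(\mu,\delta)=\kappa$, and any lift of $x$, we have
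\begin{equation}\label{square}
(\mu,x)=\frac{(\mu,\mu)}{2\kappa}+\frac{\kappa(x,x)}2-\frac\kappa2\,\Big|\frac\mu\kappa-x\Big|^2 .
\end{equation}

\subsection{The character formula}\label{KTsec}
In the group algebra of a Coxeter group put $C_w=\sum_yP_{y,w}(1)\,y$, where the $P_{y,w}$ are the Kazhdan--Lusztig polynomials. Let $c_w$ be the linear functional with $c_w(C_z)=\delta_{w,z}$. In terms of the inverse polynomials,
$$c_w(y)=(-1)^{\ell(y)-\ell(w)}Q_{w,y}(1).$$

Let $W(\lambda)$ be the integral Weyl group of $\lambda$ and let $M(\cdot)$ denote Verma modules. By \cite[Thm.~1.1]{KT} we have
\begin{equation}\label{KT}
\ch L(\lambda)=\sum_{\mu\in W(\lambda)(\lambda+\rho)}c(\mu)\,\ch M(\mu-\rho),
\end{equation}
with coefficients as follows.

If $\kappa\notin\bq_{>0}$ the sum is finite. In particular, for $\lambda'$ integral, regular and antidominant, the formula of \cite{KT} is equivalent to $[M(y\cdot\lambda'):L(w\cdot\lambda')]=Q_{w,y}(1)$.

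If $\kappa\in\bq_{>0}$, write $\lambda+\rho=w(\kappa\xi)$, where $\xi$ is dominant for $W(\lambda)$ and $w$ is longest in its coset modulo the stabilizer $W_\xi$. Then
$$c(\mu)=\sum_{y(\kappa\xi)=\mu}c_w(y).$$
In this case $V=V_0\times V_1\times\dots\times V_p$ and $W(\lambda)=W_1\times\dots\times W_p$, where $W_i$ is an irreducible affine Weyl group on $V_i$. We put $r_\lambda=r-\dim V_0$. The function $c_w$ is a product over the factors. For $i\geq1$ the component of $\xi$ in $V_i$ is a rational point in the closed alcove of $W_i$. The component in $V_0$ may be complex.

The weight $\lambda$ is {\bf admissible} if $\kappa\in\bq_{>0}$, $r_\lambda=r$ and $w=1$. The last condition forces $W_\xi=1$.

\subsection{Two consequences of positivity}\label{positivity}
From here until the end of section \ref{heat} we work with one irreducible affine Weyl group $W'$, acting on a Euclidean space that we again call $V$. Fix an open alcove $\sca$, and take a special vertex of $\sca$ as origin, with stabilizer $W$. In each root direction take the shortest translations that are products of two reflections. These are the roots of a simply connected simple complex group $G$, with maximal torus $T$ and weight lattice $X\subset V$. Put
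$$\wW=W\ltimes X=W'\rtimes\Omega,\qquad \sch=\bc[\wW],$$
where $\Omega$ is the stabilizer of $\sca$, and put $C_{w\omega}=C_w\omega$. A vector $\nu\in V$ is a real cocharacter of $T$, and $\exp(2\pi i\nu)\in T$ is the character $\gamma\mapsto e^{2\pi i(\nu,\gamma)}$ of $X$.

Up to a scaling of the metric, $W'$ is the Weyl group of an affine Lie algebra. The next two proofs use the modules of that algebra.

\begin{lemma}\label{tempered}
For fixed $w$, the function $|c_w(y)|$ is bounded by a polynomial in $\ell(y)$.
\end{lemma}
\begin{proof}
We may assume that $w,y\in W'$. Take $\lambda'$ integral, regular and antidominant, and use the principal grading, sending $e^\mu$ to $q^{-\mathrm{ht}(\mu-\lambda')}$ with $0<q<1$. Then $\ch M(y\cdot\lambda')$ becomes $q^{-n(y)}Z(q)$, where $Z(q)$ is a convergent product independent of $y$, and $0\leq n(y)=O(1+\ell(y)^2)$ by \eqref{square}. Also $\ch L(w\cdot\lambda')$ becomes $N_w(q)Z(q)$, where $N_w$ is a Laurent polynomial that is positive on $(0,1)$. Comparing the two characters gives
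$$0\leq Q_{w,y}(1)\leq q^{-n(y)}/N_w(q).$$
Take $q=1-1/(n(y)+2)$. Since $N_w$ has finite order of vanishing at $1$, the lemma follows.
\end{proof}

For a Schwartz function $\psi$ on $V$ put $\check\psi(v)=\int\psi(\nu)e^{2\pi i(\nu,v)}d\nu$. For $\psi=e^{-t|\nu|^2}$ we get the heat kernel
$$p_t(v)=(\pi/t)^{\dim V/2}e^{-\pi^2|v|^2/t}.$$
A function $c$ on $\wW$ of polynomial growth has a {\bf heat sum}
$$H_c(t;x,\xi)=\sum_{y\in\wW}c(y)\,p_t(y\xi-x),$$
defined for all $x,\xi\in V$, normalized or not. We write $H_w$ when $c=c_w$.

\begin{lemma}\label{positive}
If $c$ has polynomial growth and $c(C_z)\geq0$ for all $z$, then $H_c\geq0$ for $x,\xi\in\overline\sca$.
\end{lemma}
\begin{proof}
Treating each coset $W'\omega$ separately, with $\omega\xi$ in place of $\xi$, we may assume that $c$ is supported on $W'$. By continuity we may assume that $x\in\sca$ and that $\xi$ is proportional to $\lambda'+\rho$ for a dominant integral $\lambda'$. By \eqref{KT},
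$$\sum_yc(y)\ch M(y\cdot\lambda')=\sum_zc(C_z)\ch L(z\cdot\lambda')$$
has non-negative coefficients. Substitute $e^{\vep(\mu,x)}$ for $e^\mu$. The left side converges absolutely, and by \eqref{square} it is a positive multiple of $H_c(t;x,\xi)$, with $t$ proportional to $1/\vep$.
\end{proof}

\section{Two-sided cells}\label{cells}

In this section we state the results on cells that we use. All of them are specialized at $q=1$.

\subsection{The asymptotic ring}
The basis $\{C_z\}$ of $\sch$ has non-negative structure constants. Write $z\preceq z'$ if $C_z$ occurs in some product $C_aC_{z'}C_b$. The equivalence classes are the two-sided cells, and they are stable under inversion. Lusztig \cite[Thm.~4.8]{L4} matched them with the nilpotent orbits of $G$. Bezrukavnikov \cite{B2} proved that $\preceq$ becomes the closure order. The identity corresponds to the regular orbit.

Fix a cell $\cc$ and an $\mathfrak{sl}_2$-triple $(e,h,f)$ for its orbit. Let $F_\bc$ be the centralizer of the triple in $G$, with maximal compact subgroup $F$. Let $J$ be Lusztig's asymptotic algebra of $\cc$, with basis $\{j_z:z\in\cc\}$. The $C_z$ with $z$ not strictly above $\cc$ span a two-sided ideal $I\subset\sch$. Let $a\mapsto\bar a$ be the linear map $I\to J$ sending $C_z$ to $j_z$ for $z\in\cc$, and to $0$ otherwise.

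\medskip\noindent{\bf (J1)} \cite{L2,L3} There are unital homomorphisms $\phi,\phi':\sch\to J$ such that
$$\overline{ya}=\phi(y)\bar a,\qquad\overline{ay}=\bar a\,\phi'(y)\qquad(a\in I,\ y\in\sch).$$
The map $\phi$ sends $\bc[X]^W$ into the center of $J$, and $J$ is a finite module over it. There is a linear form $\mathrm{Tr}$ on $J$ with $\mathrm{Tr}(j_{w^{-1}}j_z)=\delta_{w,z}$.

\medskip
For semisimple $s\in F_\bc$, let $\mathcal B_e^{(s)}$ be the Springer fiber of $e$ in the connected group $Z_G(s)$. Conjugate $s$ into $T$, let $W_s$ be its stabilizer in $W$, and put
$$\scm(e,s)=\Ind_{W_s\ltimes X}^{\wW}\big(s\otimes\sgn\otimes H^*(\mathcal B_e^{(s)})\big).$$
The Springer action is normalized to be trivial on $H^0$.

\medskip\noindent{\bf (J2)} (\cite[Thms.~4.2, 4.8]{L4}, \cite{Kato}) The simple $J$-modules $S(s,\varrho)$ are indexed by the $F_\bc$-conjugacy classes of pairs $(s,\varrho)$, where $\varrho$ is an irreducible representation of $\pi_0Z_{F_\bc}(s)$ occurring in $\scm(e,s)$. As a $\wW$-module via $\phi$, $S(s,\varrho)$ has the same composition factors as $\mathrm{Hom}(\varrho,\scm(e,s))$.

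\medskip\noindent{\bf (J3)} \cite{B1,BO,B2} There is a finite $F_\bc$-set $Y$ of centrally extended points such that $J$ is the convolution algebra of equivariant vector bundles on $Y\times Y$. The $j_z$ are the irreducible bundles, and $j_{z^{-1}}$ is the transposed dual of $j_z$. Thus the character ring of $F$ maps to the center of $J$. An element $\chi\in\bc[X]^W$ acts as the class function $g\mapsto\chi(\zeta g)$ on $F$, for a fixed central element $\zeta\in F$. (The value of $\zeta$ depends on sign conventions and will not matter.)

\subsection{A family of modules}\label{family}
For $g\in F$, take the trace of $g$ on the fibers of a bundle over $Y^g\times Y^g$. This defines a representation $\pi_g$ of $J$ on a sum of lines indexed by $Y^g$, the lines being the fibers over $g$ of the central extensions. It varies continuously with $g$. Since $\pi_g(j_{z^{-1}})$ is the adjoint of $\pi_g(j_z)$, it is semisimple. Counting invariant sections over the diagonal gives
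\begin{equation}\label{plancherel}
\mathrm{Tr}(j)=\int_F\tr\pi_g(j)\,dg .
\end{equation}

We view $\pi_g$ also as a $\wW$-module via $\phi$. Its weights are conjugates of $\zeta g$, so translations have eigenvalues of modulus one. Putting the generators of $X$ in triangular form, we see that $\|\pi_g(\phi(y))\|$ is bounded by a polynomial in $\ell(y)$, uniformly in $g$.

A simple $J$-module $S$ on which the characters of $F$ act by evaluation at $g\in F$ occurs in $\pi_g$. Indeed, the family $(\pi_g)$ is faithful by \eqref{plancherel}. Hence each $j\in J$ satisfies a Cayley--Hamilton equation over the character ring of $F$. This shows that the ideal $\ker\pi_g$ acts on $S$ by nilpotent operators, hence by zero.

\section{The shortest frequency}

For a finite dimensional $\wW$-module $U$ and $\nu\in V$, let $U_\nu$ be the generalized weight space of $X$ for $\exp(2\pi i\nu)$. Let $W_\nu$ be the stabilizer of $\nu$ in $W$, and put
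$$U[\nu]=(U_\nu)^{W_\nu}.$$
This is an exact functor of $U$. It depends on the point $\nu$, and not only on the automorphism $\exp(2\pi i\nu)$. We call $\nu$ a {\bf frequency} of $U$ if $U[\nu]\neq0$. In this section we find the shortest frequencies belonging to the cell $\cc$.

\subsection{The Dynkin point}
Put $\sigma=|h|^2/4$ and $s_h=\exp(\pi ih)$. For a sufficiently small $\eta>0$, let $B$ be the ball $|\nu|^2<\sigma+\eta^2$.

\begin{lemma}\label{dynkin}
Every frequency $\nu$ of $\scm(e,s)$ satisfies $|\nu|^2\geq\sigma$. If $\nu\in B$, then:
\begin{enumerate}
\item $s=s_h\exp(2\pi iz)$ for a real cocharacter $z$ of $F_\bc$ with $|z|^2=|\nu|^2-\sigma$;
\item $\nu$ is conjugate to $h/2+z$, and $\dim\scm(e,s)[\nu]=1$.
\end{enumerate}
Exactly one simple $J$-module $S_0$ has a frequency with $|\nu|^2=\sigma$.
\end{lemma}
\begin{proof}
Let $Z=Z_G(s)$. After conjugation we regard $\nu$ as a real cocharacter of $Z$ with $\exp(2\pi i\nu)=s$. It takes integer values on the roots of $Z$, and it defines a parabolic subgroup $P_\nu\subset Z$ whose Levi factor has Weyl group $W_\nu$. The space $\scm(e,s)[\nu]$ is the part of $H^*(\mathcal B_e^{(s)})$ on which $W_\nu$ acts by the sign. By \cite{BM}, this is the cohomology, shifted in degree, of the variety of $Z$-conjugates of $P_\nu$ whose nilradical contains $e$. Take any point of this variety and call it $P_\nu$. Then $e$ lies in degrees $\geq1$ for $\nu$.

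Let $P_h\subset Z$ be the parabolic subgroup defined by $h$, and choose a maximal torus in $P_\nu\cap P_h$. Conjugating $\nu$ by $P_\nu$ and $h$ by $P_h$ gives real cocharacters $\nu'$ and $h'$ of this torus. Both $\nu'$ and $h'/2$ belong to the convex set of cocharacters for which $e$ lies in degrees $\geq1$. By the optimality of the Dynkin cocharacter \cite{Kempf,Premet}, $h'/2$ is the shortest vector in that set. Hence
\begin{equation}\label{convex}
|\nu|^2\geq\sigma+|z|^2,\qquad\text{where } z=\nu'-h'/2 .
\end{equation}

Suppose that $\nu\in B$, so that $|z|<\eta$. The roots of $Z$ take values in $\frac12\bz$ on $z$, so they vanish on $z$. Thus $z$ is central in $Z$. It is orthogonal to $h'$, so \eqref{convex} is an equality. We also get $P_\nu=P_h$, so the variety above is a point. Finally $\exp(\pi ih')=s\exp(-2\pi iz)$ is central in $Z$, so it equals $s_h$. This proves 1 and 2.

If $|\nu|^2=\sigma$ then $s=s_h$. Conversely $h/2$ is a frequency of $\scm(e,s_h)$, because the nilradical of $P_h$ contains $e$. Its multiplicity is one, so by (J2) it belongs to just one $S(s_h,\varrho)$.
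\end{proof}

If $e$ lies in the closure of a different orbit, with Dynkin element $h_1$, then a conjugate of $e$ lies in degrees $\geq1$ for $h_1/2$. The argument for \eqref{convex}, applied in $G$, gives $|h_1|>|h|$. We shrink $\eta$ so that $|h_1|^2/4>\sigma+\eta^2$ for all such orbits.

\subsection{Removing the higher cells}
We transport the action of $\wW$ on functions through $\psi\mapsto\check\psi$. So $W$ acts on $\psi$ in the usual way, and $\gamma\in X$ acts by multiplication by $e^{-2\pi i(\nu,\gamma)}$. This action commutes with multiplication by $W$-invariant functions. Let $a\mapsto a^\flat$ be the linear extension of $y\mapsto y^{-1}$; it preserves $I$. Fix a radial function $\beta\in C_c^\infty(B)$ equal to $1$ for $|\nu|^2\leq\sigma+\eta^2/2$.

\begin{lemma}\label{division}
There are finitely many $a_i\in I$ and $\psi_{i,\xi}\in C_c^\infty(B)$, depending smoothly on $\xi\in V$, such that
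$$\beta(\nu)\,e^{-2\pi i(\nu,\xi)}=\sum_ia_i^\flat\,\psi_{i,\xi}.$$
\end{lemma}
\begin{proof}
The left module $\sch/I$ is filtered by the asymptotic algebras of the cells strictly above $\cc$. A simple $\sch/I$-module is a quotient of one of these. By (J1) it is then a quotient of a finite dimensional module over that algebra. By (J2), Lemma \ref{dynkin} and our choice of $\eta$, it has no frequency in $B$.

The holomorphic functions on $V_\bc$ form a vector bundle over $V_\bc/W$, on which $\wW$ acts fiberwise. Let $U$ be its fiber at the image of $\nu\in B$. The component of the function $1$ at $\nu$ lies in $U[-\nu]$ and generates $U$. So $-\nu$ is a frequency of every simple quotient of $U$, and therefore $IU=U$.

Thus, for suitable $a_i\in I$, the bundle map $(\psi_i)\mapsto\sum a_i^\flat\psi_i$ is surjective near the image of $\nu$, and has a local splitting. Apply the splitting to $e^{-2\pi i(\nu,\xi)}$. Then patch over the support of $\beta$ by a $W$-invariant partition of unity, and multiply by $\beta$.
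\end{proof}

\subsection{Poisson summation}
Let $U$ be a finite dimensional $\wW$-module with unitary weights. For $x\in V$ put
$$K_U(\psi;x)=\sum_{y\in\wW}\check\psi(y^{-1}x)\,y\ \in\ \mathrm{End}(U).$$

\begin{lemma}\label{poisson}
The operator $K_U(\psi;x)$ depends only on finite jets of $\psi$ at the frequencies of $U$. Each frequency contributes nontrivially for some $x$. If $\dim U[\nu]=1$, then multiplying $\psi$ by a smooth $W$-invariant function $m$ multiplies the contribution of $\nu$ by $m(\nu)$.
\end{lemma}
\begin{proof}
On $U_\nu$ the translation $\gamma$ acts as $e^{2\pi i(\boldsymbol\nu,\gamma)}$, where $\boldsymbol\nu$ is a vector of commuting operators and $\boldsymbol\nu-\nu$ is nilpotent. Define $\psi(\boldsymbol\nu)$ by Taylor's formula on $U_\nu$, and by zero on the other weight spaces. Poisson summation over $X$ gives, up to a positive constant,
$$K_U(\psi;x)=\sum_\nu\ \sum_{u\in W/W_\nu}u\,e^{2\pi i(\boldsymbol\nu,u^{-1}x)}\Big(\sum_{v\in W_\nu}v\Big)\psi(\boldsymbol\nu).$$
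The operator in parentheses maps $U_\nu$ onto $U[\nu]$, which proves the first assertion. As functions of $x$, the terms for different $u$ have different exponents $u\nu$, which proves the second. For the third, $m(\boldsymbol\nu)$ commutes with $W_\nu$ and acts on the line $U[\nu]$ by $m(\nu)$.
\end{proof}

\section{Heat sums}\label{heat}

This section proves the following result.

\begin{prop}\label{key}
Let $w\in\cc$. The limit
$$A_w(x,\xi)=\lim_{t\to\infty}t^{\dim F/2}\,e^{\sigma t}\,H_w(t;x,\xi)$$
exists locally uniformly on $V\times V$, together with all derivatives in $x$. It is real analytic and satisfies $\Delta_xA_w=\Delta_\xi A_w=-4\pi^2\sigma A_w$. If $x\in\sca$, $\xi\in\overline\sca$ and $w$ is longest in $wW_\xi$, then $A_w(x,\xi)>0$.
\end{prop}

Here $W_\xi$ is the stabilizer in $W'$. We first prove the proposition with an undetermined integer $n$ in place of $\dim F$, and identify $n$ at the end.

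\subsection{Existence of the limit}
We have $H_w=\sum_yc_w(y)\check\psi(y^{-1}x)$ for $\psi=e^{-t|\nu|^2}e^{-2\pi i(\nu,\xi)}$. Every Schwartz seminorm of $(1-\beta)\psi$ is $O(e^{-(\sigma+\eta^2/3)t})$. By Lemma \ref{tempered} the same bound holds for its contribution to $H_w$, so we may discard this part.

To $\beta\psi$ we apply Lemma \ref{division}. Its contribution is
$$\sum_i\sum_yc_w(ya_i)\,\big(e^{-t|\nu|^2}\psi_{i,\xi}\big)^{\vee}(y^{-1}x).$$
By (J1) we have $c_w(ya_i)=\mathrm{Tr}(j_{w^{-1}}\phi(y)\bar a_i)$. By \eqref{plancherel} and the uniform bound of section \ref{family}, the contribution equals
\begin{equation}\label{integral}
\int_F\ \sum_i\tr\Big(\pi_g(j_{w^{-1}})\,K_{\pi_g}\big(e^{-t|\nu|^2}\psi_{i,\xi};x\big)\,\pi_g(\bar a_i)\Big)\,dg .
\end{equation}

Let $d(g)$ be the distance between the conjugacy classes of $\zeta g$ and $s_h$ in $G$. That is, $d(g)$ is the least value of $|\nu-\nu'|$ with $\exp(2\pi i\nu)$ and $\exp(2\pi i\nu')$ in these two classes. The module $\pi_g$ is a direct sum of modules $S(s,\varrho)$ with $s$ conjugate in $G$ to $\zeta g$. By Lemma \ref{dynkin}, a frequency $\nu\in B$ of such a summand has multiplicity one, and $|\nu|^2=\sigma+d(g)^2$ provided $\eta$ is small. So by Lemma \ref{poisson}, the integral \eqref{integral} is
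$$e^{-\sigma t}\int_Fe^{-t\,d(g)^2}\,\tr\big(\pi_g(j_{w^{-1}})R_g\big)\,dg,\qquad
R_g=\sum_iK_{\pi_g}(\psi_{i,\xi};x)\,\pi_g(\bar a_i).$$
The trace is a class function of $g$. It is continuous in $(g,x,\xi)$, and so are its $x$-derivatives.

Since $s_h^2=1$, the zero set of $d$ is a finite union of conjugacy classes of $F$. Let $g$ belong to it. Every nearby element is conjugate to some $g\exp(2\pi iz)$, where $z$ is a small real cocharacter of $Z_F(g)$, and there $d=|z|$. So near the class of $g$, the function $d$ is the distance to that class.

Suppose that $d(g)=0$ and that $R_{g_k}\neq0$ along a sequence $g_k\to g$. Then $\pi_{g_k}$ has a frequency $\nu_k\in B$. By Lemma \ref{dynkin} we may assume that $\nu_k$ tends to a conjugate $\nu_0\in V$ of $h/2$. For large $k$ we have $W_{\nu_k}\subset W_{\nu_0}$. Sum a nonzero vector of $\pi_{g_k}[\nu_k]$ over $W_{\nu_0}/W_{\nu_k}$. The terms have distinct weights, all near $\exp(2\pi i\nu_0)$, so the sum is a nonzero $W_{\nu_0}$-invariant vector. Normalizing and passing to a limit gives $\pi_g[\nu_0]\neq0$. Hence $\pi_g$ contains $S_0$.

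The characters of $F$ act on $S_0$ by evaluation at a semisimple element $g_0\in F_\bc$. As $\zeta g_0$ is conjugate to $s_h$, we may take $g_0\in F$. By section \ref{family}, $S_0$ occurs in $\pi_g$ exactly when $g$ is conjugate to $g_0$. So $R_g$ vanishes near all the other classes on which $d=0$. Put $n=\dim Z_F(g_0)$. Laplace's method now gives
\begin{equation}\label{limit}
t^{n/2}e^{\sigma t}H_w\ \longrightarrow\ A_w:=b\,\tr\big(\pi_{g_0}(j_{w^{-1}})R_{g_0}\big),
\end{equation}
with the asserted uniformity. The constant $b>0$ and the operator $R_{g_0}$ do not depend on $w\in\cc$.

Applying $\Delta_x$ multiplies each $\psi_{i,\xi}$ by $-4\pi^2|\nu|^2$. Thus $\Delta_xA_w=-4\pi^2\sigma A_w$, by Lemma \ref{poisson}. Since $\Delta_\xi H_w=\Delta_xH_w$, the same equation holds in $\xi$, in the sense of distributions. By elliptic regularity $A_w$ is real analytic.

\subsection{Positivity of the limit}
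We first show that $A_z$ is not identically zero for some $z\in\cc$. The operator $R_{g_0}$ lies in the semisimple algebra $\pi_{g_0}(J)$. If all $A_z$ vanished, then $R_{g_0}$ would vanish for all $x$ and $\xi$. Choose $a_0\in I$ with $\bar a_0=1$. For $a\in I$, (J1) gives $\phi(a)=\overline{aa_0}=\bar a\,\phi'(a_0)$. Therefore
$$R_{g_0}\,\pi_{g_0}(\phi'(a_0))=\sum_iK_{\pi_{g_0}}(\psi_{i,\xi};x)\,\pi_{g_0}(\phi(a_i))
=K_{\pi_{g_0}}\big(\beta e^{-2\pi i(\nu,\xi)};x\big).$$
As $\xi$ varies, the exponentials span all jets of a given order on a finite set. Since $\pi_{g_0}$ has the frequency $\nu_0$, Lemma \ref{poisson} shows that the right side is not always zero. So such a $z$ exists.

Now let $w\in\cc$ be arbitrary, and choose $a,a'\in\wW$ such that $C_w$ occurs in $C_aC_zC_{a'}$. Apply Lemma \ref{positive} to $c_z$ and to the function $y\mapsto c_w(C_ayC_{a'})-c_z(y)$. In the limit we obtain, for $x,\xi\in\overline\sca$,
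$$0\leq A_z(x,\xi)\leq\sum_{y,y'}P_{y,a}(1)P_{y',a'}(1)\,A_w(yx,y'^{-1}\xi).$$
The analytic function $A_z$ cannot vanish on $\sca\times\sca$. So $A_w$ is nonzero at some pair of points, possibly un-normalized. Being analytic, it does not vanish on any open set.

Let $\xi_1\in\overline\sca$ and suppose that $w$ is longest in $wW_{\xi_1}$. The sum of the elements of $W_{\xi_1}$ is a basis element $C_{w_1}$, and $C_wC_{w_1}=|W_{\xi_1}|C_w$. Apply Lemma \ref{positive} to $c_w$ and to $y\mapsto c_w(yC_{w_1})-c_w(y)$. We get
$$A'(x,\xi):=\sum_{u\in W_{\xi_1}}A_w(x,u\xi)\ \geq\ A_w(x,\xi)\ \geq\ 0\qquad(x,\xi\in\overline\sca).$$
The function $A'$ is $W_{\xi_1}$-invariant in $\xi$, and $W_{\xi_1}\overline\sca$ contains a ball $B_1$ around $\x i_1$. So on $\sca\times B_1$ it is non-negative, superharmonic and not identically zero. By the strong minimum principle it is positive there. Hence
$$A_w(x,\xi_1)=A'(x,\xi_1)/|W_{\xi_1}|>0\qquad(x\in\sca).$$

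\subsection{The power of $t$}
Let $\chi$ be an irreducible character of $F$. By (J3), $\chi\cdot j_{w^{-1}}=\sum_z m_zj_{z^{-1}}$, where the $m_z$ are non-negative and not all zero. For $x,\xi\in\sca$, formula \eqref{limit} gives
$$\chi(g_0)A_w(x,\xi)=\sum_z m_zA_z(x,\xi)>0.$$
Thus every irreducible character of $F$ is positive at $g_0$.

Suppose that $g_0\neq1$. Take a nonzero continuous class function $\varphi\geq0$ on $F$, invariant under inversion, whose support is so close to $1$ that $(\varphi*\varphi)(g_0)=0$. The expansion of $\varphi*\varphi$ in characters converges uniformly. Its coefficients are non-negative, and that of the trivial character is positive. This is a contradiction. So $g_0=1$ and $n=\dim F$, which finishes the proof of Prop.~\ref{key}.\qed

\section{Asymptotics of characters}

We return to the notation of sections \ref{points} and \ref{KTsec}. Let $\kappa\in\bq_{>0}$. For each factor $W_i$ of $W(\lambda)$, the cell containing the component of $w$ gives a Dynkin element $h_i$ and a compact group $F_i$. We put $|h|^2=\sum|h_i|^2$ and $F=\prod F_i$, all lengths being measured in $V$.

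Let $D$ be the value of $3|h|^2/\kappa$ for $\lambda=0$. For the untwisted affinization of $\fg$ this is $12|\rho_\fg|^2/h^\vee=\dim\fg$, by the Freudenthal--de Vries formula.

\begin{thm}\label{main}
Let $\lambda$ be non-critical and let $x$ be allowed for $\lambda$. Then there is $A>0$ such that
$$\tr\big(e^{-\vep E_x},L(\lambda)\big)\ \sim\ A\,\vep^{\sw/2}e^{\pi^2\sg/6\vep}\qquad(\vep\downarrow0),$$
with the following exponents.
\begin{enumerate}
\item If $\kappa\in\bq_{>0}$, then $\sg=D-3|h|^2/\kappa$ and $\sw=r-r_\lambda+\dim F$.
\item Otherwise $\sg=D$ and $\sw\in r+2\bz_{\geq0}$.
\end{enumerate}
\end{thm}
\begin{proof}
Put
$$\Theta_\lambda(\vep,x)=\sum_\mu c(\mu)\,e^{-\vep\kappa|\mu/\kappa-x|^2/2}.$$
Assume first that all Kac coordinates of $x$ are positive. By \eqref{square} and \eqref{KT}, applied to $\lambda$ and to $0$, the trace equals $\Theta_\lambda/\Theta_0$ times a factor tending to $1$.

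Let $\kappa\in\bq_{>0}$ and put $t=2\pi^2/\kappa\vep$. Then $\Theta_\lambda$ is the product of $(t/\pi)^{r_\lambda/2}$, the heat sums of the factors $W_i$, and a Gaussian on $V_0$ that tends to $1$. Prop.~\ref{key} gives
\begin{equation}\label{theta}
\Theta_\lambda\ \sim\ A_\lambda(x)\,\vep^{(\dim F-r_\lambda)/2}\,e^{-\pi^2|h|^2/2\kappa\vep},\qquad A_\lambda(x)>0.
\end{equation}
In particular $\Theta_0\sim A_0(x)\,\vep^{-r/2}e^{-\pi^2D/6\vep}$, and assertion 1 follows. If $\kappa\notin\bq_{>0}$, then $\Theta_\lambda$ is a nonzero entire function of $\vep$, and assertion 2 follows.

Now let $x$ be an allowed point on the boundary of the alcove. Let $\varpi$ be the product of the positive real roots vanishing at $x$. The stabilizer $W_x$ lies in $W(\lambda)$, and both $\Theta_\lambda$ and $\Theta_0$ are anti-invariant under it. The character converges near $x$, being dominated by that of a parabolic Verma module. So $\Theta_\lambda/\Theta_0$ is to be replaced by $\partial_\varpi\Theta_\lambda/\partial_\varpi\Theta_0$, evaluated at $x$. Since \eqref{theta} may be differentiated, it suffices to prove that $\partial_\varpi A_\lambda(x)\neq0$ when $\kappa\in\bq_{>0}$.

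The function $A_\lambda$ is an eigenfunction of the Laplacian, so its lowest Taylor term $P$ at $x$ is harmonic. Also $P$ is anti-invariant under $W_x$, and it is non-negative on the chamber containing the alcove. Thus $P\varpi\geq0$, and $P$ is not orthogonal to the harmonic polynomial $\varpi$ on a sphere about $x$. Hence the two have the same degree, and $P$ is a nonzero multiple of $\varpi$.
\end{proof}

\begin{cor}\label{weightzero}
We have $\sw=0$ if and only if $\kappa\in\bq_{>0}$, $r_\lambda=r$ and the orbit of $e$ is distinguished. If $\hg$ has type $A_r^{(1)}$ and $q^a\tr q^{E_x}$ is a modular function for some $a$ and some allowed $x$, then $\lambda$ is admissible.
\end{cor}
\begin{proof}
The group $F$ is finite exactly when $e$ is distinguished. A modular function has $\sw=0$, by its expansion at the cusp $0$. In type $A_r^{(1)}$ all factors of $W(\lambda)$ have type $A$. There a distinguished orbit is regular, so $w=1$.
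\end{proof}

\section{Modular invariant modules}

Write $\bar\mu$ for the finite part of a weight $\mu$. The normalized character of $L(\lambda)$ is $\chi_\lambda=N_\lambda/N_0$, where
$$N_\lambda(\tau,z)=\sum_\mu c(\mu)\,e^{\pi i\tau|\bar\mu|^2/\kappa+2\pi i(\bar\mu,z)}.$$
At level $k=\kappa-h^\vee$, the matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\bz)$ sends a function $\chi$ to
$$e^{-\pi ikc|z|^2/(c\tau+d)}\ \chi\Big(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\Big).$$

\begin{thm}\label{modular}
For non-critical $\lambda$ the following are equivalent.
\begin{enumerate}
\item The weight $\lambda$ is admissible.
\item The function $\chi_\lambda$ is fixed by a subgroup of finite index in $\mathrm{SL}_2(\bz)$.
\item The translates of $\chi_\lambda$ span a finite dimensional space on which $\tau\mapsto\tau+1$ is diagonalizable.
\end{enumerate}
\end{thm}

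Condition 3 holds whenever $\chi_\lambda$ belongs to a finite set of normalized characters with $\mathrm{SL}_2(\bz)$-stable span, so this form of modular invariance is covered as well. The implication $1\Rightarrow2$ is due to Kac and Wakimoto \cite{KW1}, and $2\Rightarrow3$ is clear. The remaining implication is contained in the next two lemmas. We regard $c$ as a function of the point $v=\mu/\kappa$.

\begin{lemma}
If condition 3 holds, then $\kappa\in\bq_{>0}$, $r_\lambda=r$, and $c$ is periodic under a lattice in $V$.
\end{lemma}
\begin{proof}
For real $a$ define
$$(\mathsf U_aN)(\tau,z)=(a\tau+1)^{-r/2}\,e^{-\pi i\kappa a|z|^2/(a\tau+1)}\,N\Big(\frac\tau{a\tau+1},\frac z{a\tau+1}\Big).$$
The denominator $N_0$ is a finite sum of theta functions. So it is fixed by the analogous operator at $\kappa=h^\vee$, for some positive integer $a=n$ \cite[Ch.~13]{Kac}. The lower unipotent generator of $\mathrm{SL}_2(\bz)$ is conjugate to $\tau\mapsto\tau-1$. Condition 3 therefore gives a polynomial $P$, with simple nonzero roots, such that
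\begin{equation}\label{relation}
P(\mathsf U_n)N_\lambda=0 .
\end{equation}

Suppose that $\kappa\notin\bq_{>0}$ or $r_\lambda<r$. Then there is a real direction in which $N_\lambda$ is a finite sum of exponentials of $z$. Along lines in this direction, the terms of \eqref{relation} are such sums multiplied by Gaussians. The quadratic coefficients of these Gaussians are distinct, because $\kappa\neq0$. So each term vanishes and $N_\lambda=0$, which is false.

Hence $c$ is supported on a lattice $\Lambda\subset V$. By Lemma \ref{tempered},
$$\widehat c(\nu)=\sum_vc(v)\,e^{2\pi i(\nu,v)}$$
is a distribution, periodic under the dual lattice $\Lambda^*$. Writing each Gaussian as a Fourier integral gives
$$N_\lambda(\tau,z)=(-i\kappa\tau)^{-r/2}\,e^{-\pi i\kappa|z|^2/\tau}\,
\big\langle\widehat c,\ e^{-\pi i|\nu|^2/\kappa\tau+2\pi i(\nu,z)/\tau}\big\rangle .$$
The substitution in $\mathsf U_a$ fixes $z/\tau$ and adds $a$ to $1/\tau$. Thus $\mathsf U_a$ multiplies $\widehat c$ by $e^{-\pi ia|\nu|^2/\kappa}$. By \eqref{relation} and periodicity, $\widehat c$ is annihilated by all the functions
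$$P\big(e^{-\pi in|\nu+\gamma|^2/\kappa}\big),\qquad\gamma\in\Lambda^*.$$
These vanish at any point $\nu_1$ in the support of $\widehat c$. Their gradients there are nonzero multiples of the vectors $\nu_1+\gamma$, which span $V$. So near $\nu_1$ the distribution $\widehat c$ is a point mass.

It follows that $c$ is a finite linear combination of unitary characters of $\Lambda$. Since $c$ is integer valued, every vector of $\Lambda$ at which these characters are sufficiently close to $1$ is a period. Each vector of $\Lambda$ has a nonzero multiple of this kind, so the periods form a lattice.
\end{proof}

\begin{lemma}
If $\kappa\in\bq_{>0}$, $r_\lambda=r$ and $c$ is periodic under a lattice, then $w=1$.
\end{lemma}
\begin{proof}
Each factor of $c$ is periodic, so we may assume that $W(\lambda)$ is irreducible, with alcove $\sca$. For $v$ in the orbit of $\xi$, let $y_v$ be the shortest element with $y_v\xi=v$. Put $v_0=w\xi$.

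The numbers $c(v)$ form a row in the inverse of the matrix $(P_{y,z}(1))$, where $y$ and $z$ run over the longest elements of the cosets of $W_\xi$. With the signs $(-1)^{\ell(z)-\ell(y)}$ inserted, that matrix expresses the simple perverse sheaves on a partial affine flag variety in terms of the standard ones. Its inverse then consists of composition multiplicities. Therefore
\begin{equation}\label{sign}
\sgn(y_v)\sgn(y_{v_0})\,c(v)\geq0 .
\end{equation}

Suppose that $W_\xi\neq1$. The reflecting hyperplanes through $v_0$ cut the space of directions into chambers. The same chambers occur at $v=v_0+\gamma$, for each translation $\gamma\in W(\lambda)$. The alcove $y_v\sca$ lies in the chamber at $v$ that contains $\sca$. So $\sgn(y_v)$ takes opposite values for $\gamma$ deep inside two adjacent chambers. Both regions contain periods $\gamma$, for which $c(v)=c(v_0)=1$. This contradicts \eqref{sign}. Hence $W_\xi=1$.

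If $w\neq1$, then $c_w(1)=0$, so $c_w$ vanishes on infinitely many translations. On the other hand, proper parabolic subgroups are finite. So every sufficiently long reduced word contains a reduced word for $w$ as a subword. Thus $y\geq w$, and $Q_{w,y}(1)\geq1$, for all but finitely many $y$. This is again a contradiction.
\end{proof}

\section{Principal points and vacuum modules}

Let $\fg$ be simply laced, with weight lattice $P$ and root lattice $Q$. In this section $\rho$ is the Weyl vector of $\fg$. We apply Theorem \ref{main} to the simple affine vertex algebra $L_k(\fg)=L(k\Lambda_0)$, where $k+h^\vee=m/u>0$ is in lowest terms.

\subsection{The cell of the vacuum}
After shrinking $V$ by the factor $u$, the integral Weyl group becomes $W'=W\ltimes Q$. The highest weight becomes the principal point $\rho/m$ of \cite{RLYG}, and $\xi$ is its normalization. Let $w_m$ be the longest element of $W_\xi$. Shan, Yan and Zhao \cite{SYZ} proved that the cell of $w_m$ corresponds to the largest nilpotent orbit $\mathbb O(m)$ on which $(\ad e)^{2m}=0$.

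\begin{cor}\label{vacuum}
For the conformal grading, $L_k(\fg)$ satisfies \eqref{datum} with
$$\sg=\dim\fg-\frac{3|h|^2}{mu},\qquad\sw=\dim F.$$
Here $h$ and $F$ belong to $\mathbb O(m)$, and roots have square length $2$.
\end{cor}
\begin{proof}
Let $w$ be the longest element with $w\xi=\rho/m$. We must show that it lies in the cell of $w_m$, and $w\preceq w_m$ is clear. By \cite{LX}, the cell of $w_m$ contains a right cell of elements $z$ that are shortest in $Wz$. This right cell meets the left cell of $w_m$ \cite[3.1]{L2}. An element $z$ in the intersection is longest in $zW_\xi$, so $z\xi$ is strictly dominant. It suffices to show that $z\preceq w$.

Identify functions on $W'\xi$ with functionals on $\bc[W']C_{w_m}$, and extend them by zero to $V$. Then $c_z$ is $W$-anti-invariant. Let $n_\gamma$ be the weight multiplicities of the irreducible $\fg$-module with highest weight $mz\xi-\rho$. The operator
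$$(\Phi c)(v)=\sum_\gamma n_\gamma\,c(v+\gamma/m),\qquad v\in W'\xi,$$
commutes with $W'$, so it is the transpose of a right multiplication. Hence $(\Phi c_z)(C_w)\neq0$ implies $z\preceq w$.

The points involved in $C_w$, other than $\rho/m$, lie in $P/m$ and are shorter than $\rho/m$. They are therefore singular for $W$, and the anti-invariant function $\Phi c_z$ vanishes on them. By the Weyl character formula,
$$(\Phi c_z)(C_w)=(\Phi c_z)(\rho/m)=c_z(z\xi)=1.$$
This proves the corollary.
\end{proof}

{\bf Example:\ } For $D_4$ at level $-2$ we have $m=4$, and $\mathbb O(4)$ is the subregular orbit, with $|h|^2=24$. So $(\sg,\sw)=(10,0)$. This agrees with the character $E_4'/240\eta^{10}$ found in \cite{AK}, and shows that $\sw=0$ does not imply admissibility.

\subsection{Stable gradings of $E_8$}
Suppose that $\fg$ has type $E$ and that its principal grading of order $m$ is stable, with normalized Kac coordinate $s_0=1$. It is shown in \cite{RLYG} that $(s_1,\dots,s_r)$ is then half the weighted Dynkin diagram of a distinguished nilpotent element $e$. We have $(\ad e)^{2m}=0$, and the Springer fiber of $e$ has dimension $\ell(w_m)$. By \cite[Thm.~4.8]{L4} this is also the dimension of the Springer fiber for $\mathbb O(m)$. So $e\in\mathbb O(m)$, and Cor.~\ref{vacuum} becomes
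$$\sw=0,\qquad\sg=\dim\fg-\frac{12}{mu}\Big|\sum_{i=1}^rs_i\omega_i\Big|^2,$$
where the $\omega_i$ are the fundamental weights. Table 1 lists these cases for $E_8$, in the numbering of Bourbaki. Only its first row is admissible.

\begin{center}
{\small Table 1: Growth of $L_k(E_8)$ for $k=-30+m/u$}
$$
\begin{array}{cccc}
\hline
m&s_0\,;\,s_1\cdots s_8&\mathbb O(m)&\sg\\ \hline
30&1\,;\,11111111&E_8&248-248/u\\
24&1\,;\,11101111&E_8(a_1)&248-190/u\\
20&1\,;\,11101011&E_8(a_2)&248-156/u\\
15&1\,;\,10010101&E_8(a_4)&248-112/u\\
12&1\,;\,10010010&E_8(a_5)&248-92/u\\
10&1\,;\,00010010&E_8(a_6)&248-72/u\\
6&1\,;\,00001000&E_8(a_7)&248-40/u\\ \hline
\end{array}
$$
\end{center}

\end{document}
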